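\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.8cm,vmargin=3.2cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Convergence in law of the maximum\\ of a general branching random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the maximum of a supercritical branching random walk with finite mean family size is tight about its median if and only if its speed is finite. Outside one classical degenerate case it then converges in law, with the usual modification on a lattice, under no further assumption. For independent non-lattice steps, and family sizes with a moment of order greater than one, we also find the centring and prove convergence of the extremal process. Whatever the step distribution, the maximum of generation $n$ sits at the level above which one expects $n$ particles.
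\end{abstract}

\section{Introduction}

Start with one particle at the origin of $\R$. In each generation replace every particle by two children, each displaced from its parent by an independent copy of a random variable $\xi$. Let $M_n$ be the rightmost position in generation $n$, and let $Y_n(x)$ be the number of particles of that generation strictly to the right of $x$. The mean of $Y_n(x)$ is $2^n$ times a random walk probability, and $M_n$ is unlikely to lie far above the level at which this mean equals $1$. Harris and Roberts \cite{HR} use this example to motivate their many-to-few lemma: moments of $Y_n(x)$ reduce to questions about a few random walks, or \emph{spines}, and these moments serve to locate $M_n$.

To locate $M_n$ to within a constant in this way, one needs sharp estimates for a spine kept below a barrier. Such estimates are available only when the law of $\xi$ is well behaved. We will see that the answer does not depend on them. Suppose only that $\xi$ is non-lattice, that $\E[e^{\theta\xi}]<\infty$ for some $\theta>0$, and that $\xi$ has no atom of mass at least $1/2$ at the top of its support. We prove that
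\begin{equation}\label{headline}
M_n-\sup\{x:\E[Y_n(x)]\ge n\}\quad\text{converges in law.}
\end{equation}
If $\E[e^{\theta \xi}]=\infty$ for all $\theta>0$, then no centring makes $M_n$ tight. Convergence about the median holds more generally still: the family size and the displacements may depend on one another in any way.

Whether $M_n$ converges in law about its median is a question going back to Hammersley \cite{Ham}; see also the survey \cite{AB}. Bramson \cite{Br83} gave a complete description for branching Brownian motion. For branching random walks, Dekking and Host \cite{DH} proved tightness when the steps are bounded above, and Bramson and Zeitouni \cite{BZ} proved it under a regularity condition on their tail. Bachmann \cite{Bac} obtained convergence for log-concave steps. McDiarmid \cite{McD}, Addario-Berry and Reed \cite{ABR} and Hu and Shi \cite{HS} studied the logarithmic correction. The main result of the subject is that of A\"id\'ekon \cite{Aid}. He proved convergence for non-lattice walks whose spine is centred with finite variance and whose families satisfy conditions of $L\log^2L$ type. Bramson, Ding and Zeitouni \cite{BDZ} gave a second proof for independent steps, and Madaule \cite{Mad} obtained the extremal process. Barral, Hu and Madaule \cite{BHM} treated a class of walks whose spine has a drift and a regular heavy tail. As far as we know, even tightness has been open for a general step distribution with an exponential moment.

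Our aim is to remove these conditions, and we do so without any barrier estimate. The first idea is to compare generation $n+1$ with generation $n$. If their laws differ, a spine must stay for a long time in the region where they differ, and we show that this is exponentially unlikely. This is a nonlinear relative of the ratio limit theorem of Chung and Erd\H{o}s \cite{CE}, and is close in spirit to the entropy criterion of \cite{KV}. It shows that every subsequential limit is a travelling wave, and these were classified by Alsmeyer, Biggins and Meiners \cite{ABM}. The second idea is an approximate conservation law, based on Han's inequality \cite{Han}, which produces the factor $n$ in (\ref{headline}). The cycle lemma, used in this context in \cite{McD}, suggests the same factor.

Section \ref{setup} describes the model and its spine, and Section \ref{results} states the results. Examples follow in Section \ref{examples}. We prove the comparison inequality in Section \ref{comparison}, deduce tightness and convergence in Section \ref{proofs}, and identify the centring in Section \ref{centring}.

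\section{The walk and its spine}\label{setup}

We begin with one particle at $0$. Each particle has children whose displacements from it form an independent copy of a random vector $(\xi_1,\dots,\xi_L)$ of random length $L\ge0$. Our standing assumption is
\[1<\rho:=\E[L]<\infty .\]
Write $G(n)$ for generation $n$, $X_v$ for the position of particle $v$, $(\F_n)$ for the natural filtration, and $p>0$ for the survival probability. We set $M_n=-\infty$ when $G(n)$ is empty. Define
\[\mu(B)=\E\Big[\sum_{i\le L}\ind_{\{\xi_i\in B\}}\Big],\qquad \hat\mu(\theta)=\int e^{\theta z}\mu(dz),\qquad A_n(x)=\E[Y_n(x)]=\mu^{*n}\big((x,\infty)\big).\]

If $\hat\mu(\theta)<\infty$ for some $\theta>0$, the theorem of Hammersley, Kingman and Biggins \cite{Ham,Kin,Big} says that, almost surely on survival,
\begin{equation}\label{speed}
\frac{M_n}{n}\to\gamma:=\inf_{\theta>0}\frac{\log\hat\mu(\theta)}{\theta}.
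\end{equation}
Call the walk \emph{non-degenerate} if $\gamma<\infty$ and the infimum is attained. The minimiser $\theta_*$ is then unique, by strict convexity. By letting $\theta\to0$ and $\theta\to\infty$, and using lower semicontinuity, one sees that a finite infimum fails to be attained in just one case: the support of $\mu$ has a largest point $b$, and $\mu(\{b\})\ge1$. That case behaves differently; see \cite{Br78,DH}.

A non-degenerate walk is \emph{lattice} if $\mu$ is carried by $a+\kappa\Z$ for some $a$ and some $\kappa>0$. We then take $\kappa$ maximal and put $\Gamma_n=na+\kappa\Z$. In the non-lattice case put $\Gamma_n=\R$ and $\kappa=1$. In both cases $\Gamma=\{(n,x):n\in\Z,\ x\in\Gamma_n\}$ is a group.

\subsection{The spine measure $\Q$}

In all proofs about non-degenerate walks we replace $\xi_i$ by $\theta_*(\xi_i-\gamma)$. Thus $\gamma=0$, $\theta_*=1$ and
\begin{equation}\label{norm}
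\hat\mu(1)=1,\qquad \hat\mu(\theta)>1\ \text{ for all }\theta\ge0,\ \theta\ne1 .
\end{equation}
In particular $\mu$ charges $(0,\infty)$, and $Q(dz)=e^z\mu(dz)$ is a probability measure. The left derivative of $\hat\mu$ at $1$ is non-positive and $\mu$ is finite, so $Q$ has a finite mean, which is at most $0$.

Under $\Q$, let $(\xi^t,\iota_t)$, $t\ge1$, be independent families, each with one marked child, with law
\[\Q[F(\xi^t,\iota_t)]=\E\Big[\sum_{i\le L}e^{\xi_i}F(\xi,i)\Big].\]
The spine $S_k=\sum_{t\le k}\xi^t_{\iota_t}$ is a random walk with step law $Q$. This is the one-spine measure of \cite{HR,Lyo}.

\subsection{The recursion and its fixed points}

For $F:\R\to[0,1]$ put
\[TF(x)=1-\E\Big[\prod_{i\le L}\big(1-F(x-\xi_i)\big)\Big].\]
The map $T$ is monotone, continuous under pointwise limits, and satisfies $TF\le\mu*F$. On constants it acts as $g(t)=1-\E[(1-t)^L]$, and $g(t)>t$ for $t\in(0,p)$. Given $u_0$, we write
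\[u_n(x)=T^nu_0(x)=1-\E\Big[\prod_{v\in G(n)}\big(1-u_0(x-X_v)\big)\Big].\]
The choice $u_0=\ind_{(-\infty,0)}$ gives $u_n(x)=\P(M_n>x)$.

Under (\ref{norm}), call $u_0:\R\to[0,1]$ \emph{admissible} if it is non-increasing, not identically zero, and $u_0(x)\le Ce^{-x}$. Then every $u_n$ is non-increasing, and for each $\eps>0$,
\begin{equation}\label{basic}
u_n(x)\le Ce^{-x},\qquad \sup_xu_n(x)\le\P(G(n)\neq\emptyset)\to p,\qquad u_n(-\eps n)\to p .
\end{equation}
For the last statement, apply (\ref{speed}) to the subtrees rooted in a distant fixed generation. This shows that $Y_n(-\eps n/2)\to\infty$ on survival, and $u_0$ is bounded away from zero on a left half-line.

We use the following result of \cite{ABM}, where it is stated for the weights $e^{\xi_i}$. The hypotheses there hold because $\hat\mu(1)=1<\hat\mu(\theta)<\infty$ for $\theta\in[0,1)$.

\begin{thmA}[Alsmeyer, Biggins and Meiners]
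Assume (\ref{norm}). There is an $\F_\infty$-measurable random variable $Z\in[0,\infty)$, not almost surely zero, such that $Z=\sum_{v\in G(k)}e^{X_v}Z_v$ almost surely for every $k$, where $Z_v$ is the same function of the subtree of $v$. Put
\[\Phi(x)=1-\E[\exp(-Ze^{-x})].\]
Suppose that $\Psi:\R\to[0,1]$ is non-increasing and right-continuous, tends to $0$ at $+\infty$, takes some value in $(0,1)$, and satisfies $T\Psi=\Psi$. Then there is $c\in\R$ such that $\Psi(x)=\Phi(x-c)$ for all $x$ in the closed subgroup of $\R$ generated by the support of $\mu$.
\end{thmA}

Since $\P(Z>0)$ is a positive fixed point of $g$, it equals $p$. Hence $Z>0$ exactly on survival, and $\Phi$ decreases continuously and strictly from $p$ to $0$.

\section{The main results}\label{results}

We state the results in the original coordinates. The variable $Z$ is that of the normalised walk.

\begin{thm}[Tightness]\label{tight}
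There are constants $m_n$ such that $(M_n-m_n)$ is tight, conditionally on survival, if and only if $\hat\mu(\theta)<\infty$ for some $\theta>0$.
\end{thm}

\begin{thm}[Convergence]\label{conv}
For every non-degenerate walk there are constants $m_n$, with $m_{n+1}-m_n\to\gamma$, such that for every $k\ge0$,
\[\sup_{x\in\Gamma_n}\Big|\P(M_n\le x\,|\,\F_k)-\E\big[\exp\big(-Ze^{-\theta_*(x-m_n)}\big)\,\big|\,\F_k\big]\Big|\to0\quad\text{almost surely.}\]
In particular, in the non-lattice case and conditionally on survival, $M_n-m_n$ converges in law to $(\log Z+\mathcal G)/\theta_*$, where $\mathcal G$ is an independent standard Gumbel variable.
\end{thm}

For branching Brownian motion, this form of the limit is due to Lalley and Sellke \cite{LS}. Now let
\[a_n=\sup\{x:\E[Y_n(x)]\ge n\}.\]

\begin{thm}[The centring]\label{centre}
Consider a non-degenerate, non-lattice walk. Suppose that the $\xi_i$ are independent, identically distributed and independent of $L$, and that $\E[L^{1+\alpha}]<\infty$ for some $\alpha\in(0,1]$. Then Theorem \ref{conv} holds with $m_n=a_n+c$ for a constant $c$.

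Moreover the point processes $\sum_{v\in G(n)}\delta_{X_v-a_n}$ converge in law for the vague topology. For every bounded non-decreasing $f\not\equiv0$ that vanishes on a left half-line, there is $C(f)\in(0,\infty)$ such that
\[\E\Big[\exp\Big(-\sum_{v\in G(n)}f(X_v-a_n)\Big)\Big]\to\E[e^{-C(f)Z}].\]
\end{thm}

\begin{rmk}
We do not identify the centring for dependent or lattice displacements. Nor do we treat families of infinite mean size, some of which are covered by \cite{Aid}.
\end{rmk}

\section{Examples}\label{examples}

The first two examples use the normalisation (\ref{norm}) and the hypotheses of Theorem \ref{centre}. The many-to-one formula reads $A_n(x)=\Q[e^{-S_n};S_n>x]$.

\subsection{Centred spines}
Suppose that $Q$ has mean zero and that $S_n/B_n$ converges in law to a stable variable of index in $(1,2]$. Stone's local limit theorem \cite{Sto} gives $A_n(x)\sim ce^{-x}/B_n$ for $x=o(B_n)$. Therefore
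\[M_n+\log(nB_n)\quad\text{converges in law on survival.}\]
With finite variance this is the familiar correction $\frac32\log n$.

\subsection{Corrections of any sublinear size}
Let $\eps_n>0$ tend to $0$. Choose $z_1\ge4$ and $z_{k+1}\ge2z_k$, put $\eta_k=2^{-k-2}/z_k$, and let
\[Q=\Big(1-\sum_k\eta_k\Big)\mathrm{Unif}[-2,-1]+\sum_k\eta_k\delta_{z_k}.\]
Take $\mu(dz)=e^{-z}Q(dz)$, with Poisson family sizes. Then $1<\rho<9$. Also (\ref{norm}) holds, because $Q$ has negative mean and no positive exponential moment. With $t=1/z_k$ we have $\int_{z\le z_k}e^{tz}Q(dz)\le1-t/4$. Separating the lines of descent that take a step larger than $z_k$ gives
\[A_n(-\eps_nn)\le e^{2\eps_nn-tn/4}+n9^ne^{-z_{k+1}}.\]
Given $z_k$, choose $n\ge k+2$ with $\eps_n\le t/8$, and then choose $z_{k+1}$ so large that the last term is at most $1$. Thus $a_n\le-\eps_nn$ infinitely often. The correction to the linear speed can be as large as we like within $o(n)$, and $M_n-a_n$ still converges.

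\subsection{Additive martingales and partition functions}
Let $W_n(\beta)=\sum_{v\in G(n)}e^{\beta(X_v-\gamma n)}$. Seneta--Heyde normings for the martingale $W_n(\theta_*)$ were found in \cite{AS} under A\"id\'ekon's conditions, and in \cite{BM} for stable spines; see also \cite{BK}. The proof of Theorem \ref{conv} shows that such a norming exists with no moment condition.

\begin{cor}\label{SH}
For a non-degenerate non-lattice walk and each $\beta\ge\theta_*$, there are constants $c_n>0$ such that $\E[e^{-tW_n(\beta)/c_n}]\to\E[\exp(-t^{\theta_*/\beta}Z)]$ for all $t>0$. If $\beta=\theta_*$, then $W_n(\beta)/c_n\to Z$ in probability.
\end{cor}

\section{A comparison inequality along the spine}\label{comparison}

In this section we assume (\ref{norm}).

\begin{prop}\label{key}
Let $u_0$ be admissible, let $(r,s)\in\Gamma$ and let $\lambda>\max(1,e^{-s})$. There are $c,C>0$ such that
\[u_{n+r}(x+s)\le\lambda u_n(x)+Ce^{-x-cn}\qquad\text{for all }x\in\R,\ n\ge2|r|.\]
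The same holds with $A$ in place of $u$, for every $\lambda>e^{-s}$.
\end{prop}

\begin{proof}
Choose $\eta\in(0,1)$ with $\frac{1+\eta}{1-\eta}e^{\eta-s}\le\lambda$. Let $\Sigma$ be the support of $\mu$. Consider the pairs $(\ell'-\ell,z'-z)$, where $z$ is a sum of $\ell\ge1$ elements of $\Sigma$ and $z'$ is a sum of $\ell'\ge1$ elements. They form the group generated by $\{1\}\times\Sigma$, which equals $\Gamma$ in the lattice case and is dense in $\Gamma$ otherwise. So we can fix $\ell\ge1$ with $\ell+r\ge1$, and Borel sets $I,I'$, such that
\begin{equation}\label{sets}
\Q(S_\ell\in I)>0,\qquad\Q(S_{\ell+r}\in I')>0,\qquad I'-I\subset(s-\eta,s].
\end{equation}
Put $J=\max(\ell,\ell+r)$, and for $n\ge|r|$ define
\[w_n(y)=e^yu_n(y),\qquad D_n(y)=e^y\big(u_n(y)-\lambda u_{n-r}(y-s)\big)_+ .\]
Then $0\le D_n\le w_n\le C$. We must show that $\sup_yD_n(y)$ decays exponentially.

\emph{Step 1: both functions follow the same spine.} For numbers $a_i,b_i\in[0,1]$, telescoping gives
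\[1-\prod_i(1-a_i)=\sum_ia_i\prod_{l<i}(1-a_l),\qquad \prod_i(1-b_i)-\prod_i(1-a_i)\le\sum_i(a_i-b_i)_+\prod_{l<i}(1-a_l).\]
Since $\lambda\ge1$, the first identity shows that $T(\min(1,\lambda F))\le\lambda TF$. Apply both formulas with $a_i=u_{n-1}(y-\xi_i)$ and $b_i=\min(1,\lambda u_{n-1-r}(y-\xi_i-s))$, and iterate. For fixed $n\ge J+|r|$ and $y$, put
\[\Pi_i=\prod_{t\le i}\ \prod_{l<\iota_t}\big(1-u_{n-t}(y-S_{t-1}-\xi^t_l)\big),\qquad 0\le i\le J .\]
We find that $\Pi_iw_{n-i}(y-S_i)$ is a $\Q$-martingale and $\Pi_iD_{n-i}(y-S_i)$ is a $\Q$-submartingale. If $B$ denotes the event $\{D_{n-\ell}(y-S_\ell)>0\}$, it follows that
\begin{equation}\label{Dsub}
D_n(y)\le\Q\big[\ind_B\Pi_JD_{n-J}(y-S_J)\big].
\end{equation}

\emph{Step 2: a uniform loss in every block.} Suppose that $w_n(y)>0$, and let $R_i=\Pi_iw_{n-i}(y-S_i)/w_n(y)$, a martingale of mean one. Define $\eps\in[0,1]$ by
\[\Q\big[\ind_B\sqrt{\Pi_JR_J}\big]=1-\eps .\]
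We claim that $\eps\ge\eps_0$ for some $\eps_0>0$ that does not depend on $n$ or $y$.

By Cauchy--Schwarz, $\Q[\ind_B\Pi_J]\ge(1-\eps)^2$. Expanding the square gives $\Q[(\ind_B\sqrt{\Pi_J}-\sqrt{R_J})^2]\le2\eps$. Hence, for $i\le J$,
\[\Q[1-\ind_B\Pi_i]\le2\eps,\qquad \Q|R_i-1|\le\Q|R_J-1|\le2\sqrt{2\eps}+2\eps .\]
So, outside an event of probability at most $C_\eta\sqrt\eps$, the event $B$ occurs and $R_i/\Pi_i\in[1-\eta,1+\eta]$ for $i=\ell$ and $i=\ell+r$. Suppose that $C_\eta\sqrt\eps$ is smaller than both probabilities in (\ref{sets}). Then there are $z\in I$ and $z'\in I'$ with
\[D_{n-\ell}(y-z)>0,\qquad w_{n-\ell}(y-z)\le(1+\eta)w_n(y),\qquad w_{n-\ell-r}(y-z')\ge(1-\eta)w_n(y).\]
The last two inequalities, (\ref{sets}) and the monotonicity of $u_{n-\ell-r}$ give
\[u_{n-\ell}(y-z)\le\frac{1+\eta}{1-\eta}\,e^{z-z'}u_{n-\ell-r}(y-z')\le\lambda u_{n-\ell-r}(y-z-s).\]
This contradicts $D_{n-\ell}(y-z)>0$, and proves the claim.

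\emph{Step 3: iteration.} If $D_{n-J}\le K\sqrt{w_{n-J}}$ everywhere, then (\ref{Dsub}) and Step 2 give $D_n\le(1-\eps_0)K\sqrt{w_n}$ everywhere. We always have $D_n\le C\sqrt{w_n}$, and $w_n$ is bounded. Therefore $D_n\le Ce^{-cn}$.

For $A_n$, which satisfies $A_{n+1}=\mu*A_n$ and $A_n(x)\le e^{-x}$, the proof is the same with $\Pi_i=1$. The condition $\lambda\ge1$ is then not needed in Step 1.
\end{proof}

Use Proposition \ref{key} for $x\ge-cn/2$ and (\ref{basic}) for $x<-cn/2$, and then let $\lambda$ decrease. For every $(r,s)\in\Gamma$ we obtain
\begin{equation}\label{asreg}
\limsup_{n\to\infty}\ \sup_x\big(u_{n+r}(x+s)-\max(1,e^{-s})\,u_n(x)\big)\le0 .
\end{equation}

\section{Proofs of tightness and convergence}\label{proofs}

The first lemma is a version of the argument of Dekking and Host \cite{DH}.

\begin{lem}\label{DHlem}
Suppose that $u_n=T^nu_0$ is non-increasing and vanishes at $+\infty$, that $\sup_xu_n(x)\to p$, and that for some $K$,
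\[\limsup_n\sup_x\big(u_{n+1}(x+K)-u_n(x)\big)\le0.\]
Let $\bar m_n=\sup\{x:u_n(x)>p/2\}$. Then every subsequential pointwise limit $U$ of $u_n(\bar m_n+\cdot)$ has $U(-\infty)=p$ and $U(+\infty)=0$.
\end{lem}

\begin{proof}
We have $TU(\cdot+K)\le U\le p$. Hence $g(t)\le t$ for $t=U(\pm\infty)$, and both limits lie in $\{0,p\}$. Finally, $U\ge p/2$ on $(-\infty,0)$ and $U\le p/2$ on $(0,\infty)$.
\end{proof}

For a non-degenerate walk and admissible $u_0$, the hypotheses hold with $K=\kappa$. Indeed we may apply (\ref{asreg}) with $r=1$ and some $s\in\Gamma_1\cap[0,\kappa]$.

\begin{proof}[Proof of Theorem \ref{tight}]
Suppose that $\hat\mu(\theta)<\infty$ for some $\theta>0$, and let $u_n(x)=\P(M_n>x)$. Either the walk is non-degenerate, or the displacements are bounded above by some $b$, in which case $u_{n+1}(x+b)\le u_n(x)$. In both cases Lemma \ref{DHlem} and Helly's selection theorem give tightness.

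Conversely, suppose that $(M_n-m_n)$ is tight on survival. For large $K$ and all large $n$,
\[\P(M_{n+1}>m_n+2K)\le\P(\max_i\xi_i>K)+\rho\,\P(M_n>m_n+K)<p/2<\P(M_{n+1}>m_{n+1}-K).\]
Thus $m_{n+1}\le m_n+3K$, and $\P(M_n>4Kn)\to0$.

Assume that $\hat\mu=\infty$ on $(0,\infty)$, so that $\mu$ has unbounded support on the right. Let $\mu_b$ be the restriction of $\mu$ to $(-\infty,b]$. For large $b$ the sets $\{\theta\ge0:\hat\mu_b(\theta)>e^{5K\theta}\}$ are open and contain all large $\theta$. They increase with $b$ and cover $[0,\infty)$, so by compactness one of them equals $[0,\infty)$. For this $b$, delete all children with displacement greater than $b$. The remaining walk is supercritical and has speed at least $5K$, by (\ref{speed}). This is a contradiction.
\end{proof}

\begin{prop}\label{wave}
Assume (\ref{norm}) and let $u_0$ be admissible. There are constants $m_n$ such that $m_{n+1}-m_n\to0$ and $\sup_{x\in\Gamma_n}|u_n(x)-\Phi(x-m_n)|\to0$.
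\end{prop}

\begin{proof}
Choose $x_n\in\Gamma_n$ within distance $\kappa$ of $\bar m_n$. Any subsequence has a further subsequence along which $u_{n+j}(x_n+y)\to U_j(y)$ for all $j\in\Z$ and $y\in\R$. We have $U_{j+1}=TU_j$. By (\ref{asreg}), if $(j,y),(j',y')\in\Gamma$ and $y\le y'$, then
\begin{equation}\label{lip}
U_{j'}(y')\le U_j(y)\le e^{y'-y}U_{j'}(y').
\end{equation}
So $U_j(y)=\Psi(y)$ on $\Gamma$, for a single non-increasing Lipschitz function $\Psi$ on $\bigcup_j\Gamma_j$.

The closure of $\bigcup_j\Gamma_j$ is the closed group generated by the support of $\mu$. Extend $\Psi$ to it by continuity. If this group is discrete, extend $\Psi$ further to $\R$ as a right-continuous step function. Then $T\Psi=\Psi$. By Lemma \ref{DHlem}, $\Psi$ has limits $p$ and $0$ at $-\infty$ and $+\infty$, and by (\ref{lip}) it is strictly positive. Theorem A now gives $c\in\R$ with $U_j(y)=\Phi(y-c)$ on $\Gamma$.

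In particular $u_n(x_n)\in(0,p)$ for all large $n$, and we may define $m_n$ by $u_n(x_n)=\Phi(x_n-m_n)$. Along our subsequence $m_n-x_n\to c$. By monotonicity, for each fixed $j$,
\[\sup_{x\in\Gamma_{n+j}}|u_{n+j}(x)-\Phi(x-m_n)|\to0 .\]
This statement does not involve $c$, so it holds along the full sequence. The case $j=0$ is the required convergence. Taking $j=1$ and $x=x_{n+1}$, and noting that $x_{n+1}-m_{n+1}$ is bounded, gives $m_{n+1}-m_n\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv} and Corollary \ref{SH}]
By the branching property and Proposition \ref{wave}, uniformly in $x\in\Gamma_n$,
\begin{align*}
\E\Big[\prod_{v\in G(n)}\big(1-u_0(x-X_v)\big)\,\Big|\,\F_k\Big]&=\prod_{v\in G(k)}\big(1-u_{n-k}(x-X_v)\big)\\
&=\prod_{v\in G(k)}\big(1-\Phi(x-m_n-X_v)\big)+o(1).
\end{align*}
The last product is $\E[\exp(-Ze^{-(x-m_n)})\,|\,\F_k]$. Taking $u_0=\ind_{(-\infty,0)}$ proves the theorem.

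For the corollary take $u_0(x)=1-\exp(-e^{-\beta x})$ with $\beta\ge1$, and $c_n=e^{\beta m_n}$. When $\beta=1$ we obtain $\E[Ve^{-tW_n(1)/c_n}]\to\E[Ve^{-tZ}]$ for every bounded $\F_k$-measurable $V$. By approximation this holds for every bounded $\F_\infty$-measurable $V$. Expanding the square then shows that $\E[(e^{-W_n(1)/c_n}-e^{-Z})^2]\to0$.
\end{proof}

\section{Finding the centring}\label{centring}

We now assume (\ref{norm}) and the hypotheses of Theorem \ref{centre}. Fix an admissible $u_0$ such that $u_0(y)\le Ce^{-\beta y}$ for some $\beta>1$. Take $m_n$ from Proposition \ref{wave}, altering finitely many terms so that $\inf_nu_n(m_n)>0$. Note that $m_n=o(n)$. The constants $c,C>0$ may change from line to line, and depend only on the walk and on $u_0$ unless we indicate otherwise. Our goal is the following.

\begin{prop}\label{limit}
The sequence $A_n(m_n)/n$ has a limit in $(0,\infty)$.
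\end{prop}

Since the steps are independent, $TF=g(\mu*F/\rho)$. The function $g$ is concave and $0\le\rho t-g(t)\le\E[(Lt)^{1+\alpha}]$, so
\begin{equation}\label{nonlin}
TF\ge c\,\mu*F,\qquad 0\le\mu*F-TF\le C(\mu*F)^{1+\alpha}.
\end{equation}

\begin{lem}\label{tail}
For each $\theta\in(0,1)$ we have $u_n(m_n+y)\le C_\theta e^{-\theta y}$ for all $n$ and $y$.
\end{lem}

\begin{proof}
By (\ref{basic}) we may take $n$ large. Choose $\lambda\in(1,\hat\mu(\theta))$. By (\ref{nonlin}) and Proposition \ref{wave} we can fix $K$ and $\eps$ such that $u_{n+1}\ge(1-\eps)\mu*u_n$ on $[m_n+K,\infty)$ for large $n$, and
\[\lambda':=(1-\eps)\int_{[-K,K]}e^{\theta z}\mu(dz)>\lambda.\]
Let $I_n=\int_K^\infty e^{\theta y}u_n(m_n+y)\,dy$, which is finite. Integrate the inequality of Proposition \ref{key}, with $(r,s)=(1,0)$ and $x=m_n+y$, against $e^{\theta y}$ over $y\ge K$. This gives
\[\lambda'(I_n-C_\theta)\le\lambda I_n+C_\theta e^{-m_n-c_\theta n}.\]
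So $I_n$ is bounded, and the monotonicity of $u_n$ completes the proof.
\end{proof}

\subsection{An entropy}

Let $\phi(t)=t\log(e/t)$, with $\phi(0)=0$. This function is concave on $[0,\infty)$ and has its maximum at $1$. For $t_0,\dots,t_q\ge0$,
\begin{equation}\label{subadd}
\sum_i\phi(t_i)-\log(q+1)\sum_it_i\ \le\ \phi\Big(\sum_it_i\Big)\ \le\ \sum_i\phi(t_i).
\end{equation}
Fix $x\in\R$. For bounded measurable $F\ge0$ and $j\ge1$ define
\[\la F\ra_j=(\mu^{*j}*F)(x),\qquad H_j(F)=\frac1j\la\phi(F)\ra_j .\]
Let $\nu=\mu/\rho$. If $N=\la F\ra_j>0$, let $P_F$ be the exchangeable probability measure on $\R^j$ with density $\rho^jF(x-z_1-\dots-z_j)/N$ with respect to $\nu^{\otimes j}$. The next lemma says that $H$ is almost conserved by the linear evolution.

\begin{lem}\label{han}
Let $1\le q<j$ and $N=\la F\ra_j$. Then
\[H_{j-q}(\mu^{*q}*F)=H_j(F)+\frac{q\,\phi(N)}{j(j-q)}+\mathcal R,\qquad\text{with }\mathcal R\ge0 .\]
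If moreover $F$ is non-increasing, $F\le1$ and $N\ge c$, then $\mathcal R\le CN\log(q+1)/(j-q)$.
\end{lem}

\begin{proof}
We may assume that $N>0$. Let $d_i$ be the relative entropy, with respect to $\nu^{\otimes i}$, of the law of $(z_1,\dots,z_i)$ under $P_F$. For $i=j-q$ this law has density $\rho^{j-q}(\mu^{*q}*F)(x-z_1-\dots-z_{j-q})/N$. Hence
\[\la\phi(F)\ra_j=\phi(N)+N(j\log\rho-d_j),\]
and likewise for $\mu^{*q}*F$ with $j-q$ in place of $j$. Thus $\mathcal R=N\big(d_j/j-d_{j-q}/(j-q)\big)$. By exchangeability and convexity the increments $d_i-d_{i-1}$ are non-decreasing. So $d_i/i$ is non-decreasing, which is Han's inequality \cite{Han}, and $\mathcal R\ge0$.

Under the additional assumptions, $d_j\le j\log\rho-\log N\le Cj$, and so $d_q\le qd_j/j\le Cq$. Let $S$ be the sum of the last $q$ coordinates, and let $V=-\log\nu^{*q}([S,\infty))$. Since $F$ is non-increasing, $\nu^{*q}*F(y)\ge e^{-V}F(y-S)$ for every $y$. Therefore $d_j-d_{j-q}\le P_F[V]$.

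Under $\nu^{\otimes q}$ the variable $V$ is stochastically dominated by a standard exponential, so $e^{qV/(q+1)}$ has mean at most $q+1$. The entropy inequality now gives
\[P_F[V]\le(1+1/q)\big(d_q+\log(q+1)\big)\le\frac qjd_j+C\log(q+1).\]
Rearranging proves the bound on $\mathcal R$.
\end{proof}

\subsection{Polynomial bounds}

Given $F_0:\R\to[0,1]$, define $F_{i+1}=\min(1,\mu*F_i)$. Let $N=\la F_0\ra_j$. Since $\phi(\min(1,t))\ge\phi(t)$ and $\la F_i\ra_{j-i}\le N$, Lemma \ref{han} gives
\begin{equation}\label{obst}
H_{j-i-1}(F_{i+1})\ge H_{j-i}(F_i)-\frac{N\log_+N}{(j-i)(j-i-1)},\qquad 0\le i\le j-2 .
\end{equation}
Also, by (\ref{nonlin}) and induction, $T^i(\eps F_0)\ge(1-C\eps^\alpha)^i\eps F_i$ for small $\eps$. Taking $\eps=ci^{-1/\alpha}$ gives
\begin{equation}\label{obst2}
T^iF_0\ge c\,i^{-1/\alpha}F_i,\qquad i\ge1 .
\end{equation}
We deduce that, for any $x$ and any $j\ge2$,
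\begin{equation}\label{poly}
(\mu^{*j}*F_0)(x)\ge1\quad\Longrightarrow\quad T^jF_0(x)\ge c\,j^{-2-1/\alpha}.
\end{equation}
Indeed, after multiplying $F_0$ by a constant we may assume that $N=1$. Then (\ref{obst}) gives $\la\phi(F_{j-1})\ra_1\ge H_j(F_0)\ge1/j$. Since $\phi(t)\le2\sqrt t$, Cauchy--Schwarz yields $F_j(x)\ge c/j^2$, and (\ref{obst2}) applies.

From now on $n$ is large and $x=m_n$. For $0\le k<n$ put
\[N_k=\la u_k\ra_{n-k},\qquad b_k=\frac{N_k}{n-k},\qquad h_k=H_{n-k}(u_k).\]
These depend on $n$. The sequence $N_k$ is non-increasing in $k$, and $b_k\le h_k$. We will show that $h_k$ is nearly constant. For small $k$ it is proportional to $A_n(m_n)/n$, and for $k$ near $n$ it is determined by $\Phi$.

\begin{lem}\label{apriori}
We have $c\le N_k\le C(n-k)^C$. For each fixed $k\ge1$ and all large $n$, we have $h_k\ge ck^{-1/\alpha}N_0/n$.
\end{lem}

\begin{proof}
First, $N_k\ge u_n(m_n)\ge c$. Let $j=n-k$, and choose $\delta>0$ and $\eta\in(0,1)$ with $\mu([2\delta,\infty))\ge\eta$. For $i\ge1$,
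\[(\mu^{*(j+i)}*u_k)(m_n+2\delta i)\ge\eta^iN_k.\]
As $n$ is large, $m_{n+i}\le m_n+\delta i$. So if $\eta^iN_k\ge1$, then (\ref{poly}) and Lemma \ref{tail} give
\[c(j+i)^{-2-1/\alpha}\le u_{n+i}(m_n+2\delta i)\le Ce^{-\delta i/2}.\]
This fails for $i=\lceil C'\log(j+1)\rceil$ if $C'$ is large. Hence $N_k\le\eta^{-i}\le Cj^C$.

Now take $F_0=u_0$ and $j=n$ in (\ref{obst}). Since $H_n(u_0)\ge N_0/n$ and $\log_+N_0\le C\log n$, we get $H_{n-k}(F_k)\ge N_0/(2n)$ for large $n$. Apply (\ref{obst2}), recalling that $\phi$ is concave and increasing on $[0,1]$.
\end{proof}

\subsection{Approximate conservation}

\begin{lem}\label{block}
Let $j=n-k$ and $1\le q\le j/2$. Then
\begin{align}
|h_{k+q}-h_k|&\le Cb_k\log(q+1),\label{B1}\\
b_{k+q}&\le Cq^{-1/4}(h_{k+q}+b_k).\label{B2}
\end{align}
\end{lem}

\begin{proof}
\emph{Proof of (\ref{B1}).} Let $\delta_i=\mu*u_{k+i-1}-u_{k+i}\in[0,\rho]$ and $\Delta_i=\la\delta_i\ra_{j-i}=N_{k+i-1}-N_{k+i}$. Then $\sum_{i\le q}\Delta_i\le N_k$. We use repeatedly that $\log_+N_k\le C\log j$, by Lemma \ref{apriori}, and that $(q/j)\log j\le C\log(q+1)$.

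By (\ref{subadd}) and Lemma \ref{han},
\[h_{k+i}\ge H_{j-i}(\mu*u_{k+i-1})-H_{j-i}(\delta_i)\ge h_{k+i-1}-\frac{CN_k\log j}{j^2}-H_{j-i}(\delta_i).\]
Where $\delta_i\ge(q+1)^{-4/\alpha}$ we have $\phi(\delta_i)\le C\delta_i\log(q+1)$. Elsewhere, by (\ref{nonlin}),
\[\phi(\delta_i)\le C\delta_i^{1/(1+\alpha)}\delta_i^{\alpha/4}\le Cq^{-1}\mu*u_{k+i-1}.\]
Hence $H_{j-i}(\delta_i)\le C(\Delta_i\log(q+1)+N_k/q)/j$. Summing over $i\le q$ gives $h_{k+q}\ge h_k-Cb_k\log(q+1)$.

For the other direction write $\mu^{*q}*u_k=u_{k+q}+\sum_{i\le q}\mu^{*(q-i)}*\delta_i$. By (\ref{subadd}),
\[H_{j-q}(\mu^{*q}*u_k)\ge h_{k+q}+\sum_{i\le q}H_{j-q}(\mu^{*(q-i)}*\delta_i)-2b_k\log(q+1).\]
By the second part of Lemma \ref{han}, the left-hand side is at most $h_k+Cb_k\log(q+1)$. By the first part, and since $\phi(\delta_i)\ge-\delta_i\log\rho$, the $i$th term of the sum is at least $-C\Delta_i\log(q+1)/j$. This proves (\ref{B1}).

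\emph{Proof of (\ref{B2}).} Let $t=q^{1/4}$. We split $N_{k+q}=\la u_{k+q}\ra_{j-q}$ into three parts, according to the argument $y$ of $u_{k+q}$.

If $y>m_{k+q}+t$, then $\log(e/u_{k+q}(y))\ge ct$ by Lemma \ref{tail}. This part is at most $C(j-q)h_{k+q}/t$.

Next suppose that $y<m_{k+q}-t$. Fix $K\ge1$ with $\mu([-K,\infty))>1$, and let $i=\lfloor t/(K+\sup_l|m_{l+1}-m_l|)\rfloor\le q$. Then $y+Ki\le m_{k+q-i}$, so
\[\mu^{*q}*u_k(y)\ge\mu^{*i}*u_{k+q-i}(y)\ge c\,\mu([-K,\infty))^i\ge ce^{ct}u_{k+q}(y).\]
This part is at most $Ce^{-ct}N_k$.

Since $u_{k+q}\le\mu^{*q}*u_k$, the remaining part is at most $N_k$ times the probability, under $P=P_{u_k}$, that $z_1+\dots+z_{j-q}$ lies in a given interval of length $2t$. It is enough to bound this probability by $Ct/\sqrt q$.

For $\theta\in[1/2,1)$ let $Q_\theta(dz)=e^{\theta z}\mu(dz)/\hat\mu(\theta)$. Choose sets $I,I'$ at positive distance $\delta$ from each other, and $p_0>0$, such that $Q_\theta(I),Q_\theta(I')\ge p_0$ for all these $\theta$. By Lemma \ref{tail}, the density of $P$ with respect to $Q_\theta^{\otimes j}$ is at most $C_\theta\hat\mu(\theta)^je^{|m_n-m_k|}$. Now $\hat\mu(\theta)\to1$ as $\theta\uparrow1$, and $|m_n-m_k|\le\eps j+C_\eps$ for every $\eps>0$. So we can fix $\theta$ for which the density is at most $Ce^{p_0^2j/4}$. By Hoeffding's inequality, with $P$-probability at least $1-Ce^{-cj}$, each of $I$ and $I'$ contains at least $p_0j/2$ coordinates.

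Condition on such a multiset of coordinates; their order is then uniform. Among the $q$ disjoint pairs $(z_i,z_{j-q+i})$, $i\le q$, count those whose entries differ by at least $\delta$. This count has mean at least $cq$ and variance at most $Cq$. It is therefore at least $cq/2$ with probability at least $1-C/q$. Finally condition on the unordered pairs and on all the other coordinates. Then $z_1+\dots+z_{j-q}$ is a constant plus a sum of terms with independent fair signs, at least $cq/2$ of which have size at least $\delta/2$. The Littlewood--Offord inequality of Erd\H{o}s \cite{Erd} gives the bound $Ct/\sqrt q$.
\end{proof}

\begin{lem}\label{cons}
For all sufficiently large $i$ and $j$,
\[\limsup_{n\to\infty}\Big|\frac{h_{n-j}}{h_{2^i-1}}-1\Big|\le C\big(2^{-i/10}+j^{-1/10}\big).\]
\end{lem}

\begin{proof}
Put $k_0=0$, $q_l=\min(2^l,\lfloor(n-k_l)/2\rfloor)$ and $k_{l+1}=k_l+q_l$, stopping when $n-k_l=1$. The block lengths first double and then roughly halve, and $q_{l+1}\le2q_l$. For fixed $l$ and large $n$ we have $q_l=2^l$ and $k_l=2^l-1$. Call $l$ \emph{good} if $b_{k_l}\le q_l^{-1/8}h_{k_l}$.

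Suppose that $l$ is good and $q_l\ge2^{l_0}$, where $l_0$ is a large constant. By (\ref{B1}),
\begin{equation}\label{good}
|h_k/h_{k_l}-1|\le q_l^{-1/10}\qquad\text{for }k_l\le k\le k_{l+1}.
\end{equation}
Then (\ref{B2}) gives $b_{k_{l+1}}\le Cq_l^{-1/4}h_{k_{l+1}}$, so $l+1$ is good too.

We claim that every sufficiently large fixed $i$ is good for all large $n$. If $i>l_0$ is not good, then no index in $[l_0,i]$ is good. For $l_0\le l<i$, (\ref{B2}) then gives
\[b_{k_{l+1}}\le C2^{-l/4}\big(2^{(l+1)/8}b_{k_{l+1}}+b_{k_l}\big).\]
Since $l_0$ is large, $b_{k_{l+1}}\le2^{-l/8}b_{k_l}$. Consequently
\[h_{k_i}\le2^{i/8}b_{k_i}\le2^{i/8-(l_0+\dots+(i-1))/8}\cdot2N_0/n .\]
For large $i$ this contradicts the bound $h_{k_i}\ge c2^{-i/\alpha}N_0/n$ of Lemma \ref{apriori}. This proves the claim.

Thus (\ref{good}) holds for every $l\ge i$ with $k_l\le n-j$. The sum of $q_l^{-1/10}$ over these $l$ is at most $C(2^{-i/10}+j^{-1/10})$, and the lemma follows.
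\end{proof}

\subsection{The first few generations}

\begin{lem}\label{start}
For every $(r,s)\in\Z\times\R$ we have $A_{n+r}(m_n+s)/A_n(m_n)\to e^{-s}$. For each fixed $k\ge0$, the sequence $nh_k/A_n(m_n)$ has a limit in $(0,\infty)$.
\end{lem}

\begin{proof}
Fix $\beta'\in(1,\beta)$. Iterating the linear case of Proposition \ref{key} with $(r,s)=(0,-1)$ gives
\begin{equation}\label{dom}
A_n(m_n-y)\le Ce^{\beta'y}\big(A_n(m_n)+e^{-m_n-cn}\big),\qquad y\ge0 .
\end{equation}
Since $c\le N_0\le C\sum_{i\ge0}e^{-\beta i}A_n(m_n-i-1)$, it follows that $A_n(m_n)\ge c$ for large $n$. The ratio limit now follows from Proposition \ref{key}, applied to $(r,s)$ and to $(-r,-s)$.

Define measures $\sigma_k$, depending on $n$, by $\int F\,d\sigma_k=\la F\ra_{n-k}/A_n(m_n)$. The ratio limit says that $\sigma_k((-\infty,y))\to e^y$ for every $y$. We must show that
\[E_k:=\int\phi(u_k)\,d\sigma_k\]
converges. Its limit is then positive, by vague convergence.

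By (\ref{dom}), both $\int u_0\,d\sigma_0$ and $E_0$ converge to the corresponding integrals against $e^ydy$. Next, $\int\mu^{*k}*u_0\,d\sigma_k=\int u_0\,d\sigma_0$, and $\hat\mu(1)=1$. So the measures $(\mu^{*k}*u_0)\,d\sigma_k$ converge vaguely without loss of mass. Hence
\begin{equation}\label{weak}
\int F\,d\sigma_k\to\int F(y)e^ydy\quad\text{if $F$ is a.e.\ continuous and }|F|\le C\mu^{*k}*u_0 .
\end{equation}

Suppose inductively that $E_k$ converges. Write $\bar u=\mu*u_k$, $j=n-k$ and $R_n(dy,dz)=u_k(y-z)\sigma_{k+1}(dy)\mu(dz)$. Then
\[E_{k+1}-E_k=\int\big(\phi(u_{k+1})-\phi(\bar u)\big)\,d\sigma_{k+1}+\int z\,dR_n+\int\chi\,dR_n,\]
where $\chi(y,z)=\log\big(u_k(y-z)/\bar u(y)\big)-z$. By (\ref{nonlin}) and (\ref{subadd}), the first integrand is at most $C\bar u$ in absolute value. So the first term converges, by (\ref{weak}).

The $z$-marginal of $R_n$ is $\int u_k\,d\sigma_k=O(1)$ times the law of one coordinate under $P=P_{u_k}$. By exchangeability, the second term equals $j^{-1}\int(m_n-y)u_k(y)\,\sigma_k(dy)$. Since $u_k(y)\le Ce^{-y}$, we have $\int y_+u_k\,d\sigma_k\le CE_k$. Also, for every $\eps>0$,
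\[\int y_-\,d\sigma_k=\int_0^\infty\frac{A_j(m_n+t)}{A_n(m_n)}\,dt\le C\eps n+Ce^{-m_n-\eps n}.\]
As $m_n=o(n)$, the second term tends to $0$.

For the third term, let $\chi_K$ be $\chi$ truncated at $\pm K$. The function $y\mapsto\int\chi_K(y,z)u_k(y-z)\mu(dz)$ is bounded by $K\bar u$. It is a.e.\ continuous, because $u_k$ and $\bar u$ are monotone. So $\int\chi_K\,dR_n$ converges by (\ref{weak}), and it remains to prove uniform integrability. The negative part is controlled by $\int e^{-\chi}dR_n\le\int\bar u\,d\sigma_{k+1}=O(1)$. For the positive part, the monotonicity of $u_k$ gives
\[\chi(y,z)\le V(z):=-\log\big(e^z\mu([z,\infty))\big),\]
and $V\ge0$ by Markov's inequality.

We check that $Q[e^{V/3}]<\infty$. The half-line $z<0$ contributes a finite amount, because $\mu$ is finite and charges $(0,\infty)$. For $i\ge0$, the interval $[i,i+1)$ contributes at most
\[Ce^{2i/3}\int_{[i,i+1)}\mu([z,i+1))^{-1/3}\mu(dz)\le CQ([i,i+1))^{2/3}.\]
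These terms are summable by H\"older's inequality, since $Q$ has a finite mean.

Finally, the density of $P$ with respect to $Q^{\otimes j}$ is at most $Ce^{-m_n}=e^{o(n)}$. With $V_K=V\ind_{\{V>K\}}$, exchangeability and Jensen's inequality give
\[P[V_K(z_1)]\le\frac3j\log P\Big[\exp\Big(\frac13\sum_{i\le j}V_K(z_i)\Big)\Big]\le o(1)+3\log Q[e^{V_K/3}].\]
The last term tends to $0$ as $K\to\infty$. This proves uniform integrability and completes the induction.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition \ref{limit}]
For fixed $j\ge1$, Proposition \ref{wave} and bounded convergence give
\[h_{n-j}\to j^{-1}\big(\mu^{*j}*\phi(\Phi)\big)(0)\in(0,\infty).\]
With $k=2^i-1$, write
\[\frac{A_n(m_n)}n=\frac{A_n(m_n)}{nh_k}\cdot h_{n-j}\cdot\frac{h_k}{h_{n-j}} .\]
The first two factors have positive finite limits, by Lemma \ref{start} and the previous display. By Lemma \ref{cons}, all limit points of the third factor are as close to $1$ as we wish when $i$ and $j$ are large. So the upper and lower limits of the left-hand side are positive, finite and equal.
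\end{proof}

\begin{proof}[Proof of Theorem \ref{centre}]
Let $\omega$ be the limit in Proposition \ref{limit}. By Lemma \ref{start}, $A_n(m_n+s)/n\to\omega e^{-s}$ for every $s$, and so $a_n-m_n\to\log\omega$. Thus, for every $u_0$ of the kind considered in this section,
\begin{equation}\label{final}
u_n(a_n+y)\to1-\E[\exp(-\omega^{-1}Ze^{-y})],\qquad \omega=\omega(u_0)\in(0,\infty).
\end{equation}
The choice $u_0=\ind_{(-\infty,0)}$ proves the first assertion. The choice $u_0(y)=1-e^{-f(-y)}$ gives the Laplace functional, with $C(f)=1/\omega$.

It remains to check that no mass is lost. For any $s$, and all small $\eps$, we have $1-e^{-\eps f(-y)}\le\min(1,e^{-2(y+s)})$ for all $y$. Applying (\ref{final}) to $u_0(y)=\min(1,e^{-2y})$ and letting $s\to\infty$ shows that $C(\eps f)\to0$ as $\eps\to0$. Our class of test functions is closed under positive linear combinations. By the continuity theorem for Laplace transforms, any finite collection of the sums $\sum_vf(X_v-a_n)$ therefore converges jointly in law to a finite limit. Every smooth compactly supported function is a difference of two such $f$, so the point processes converge in law.
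\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABR} L.~Addario-Berry and B.~Reed. Minima in branching random walks. \emph{Ann. Probab.} 37 (2009), 1044--1079.
\bibitem{Aid} E.~A\"id\'ekon. Convergence in law of the minimum of a branching random walk. \emph{Ann. Probab.} 41 (2013), 1362--1426.
\bibitem{AS} E.~A\"id\'ekon and Z.~Shi. The Seneta--Heyde scaling for the branching random walk. \emph{Ann. Probab.} 42 (2014), 959--993.
\bibitem{AB} D.~Aldous and A.~Bandyopadhyay. A survey of max-type recursive distributional equations. \emph{Ann. Appl. Probab.} 15 (2005), 1047--1110.
\bibitem{ABM} G.~Alsmeyer, J.~D.~Biggins and M.~Meiners. The functional equation of the smoothing transform. \emph{Ann. Probab.} 40 (2012), 2069--2105.
\bibitem{Bac} M.~Bachmann. Limit theorems for the minimal position in a branching random walk with independent logconcave displacements. \emph{Adv. Appl. Probab.} 32 (2000), 159--176.
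\bibitem{BHM} J.~Barral, Y.~Hu and T.~Madaule. The minimum of a branching random walk outside the boundary case. \emph{Bernoulli} 24 (2018), 801--841.
\bibitem{Big} J.~D.~Biggins. The first- and last-birth problems for a multitype age-dependent branching process. \emph{Adv. Appl. Probab.} 8 (1976), 446--459.
\bibitem{BK} J.~D.~Biggins and A.~E.~Kyprianou. Seneta--Heyde norming in the branching random walk. \emph{Ann. Probab.} 25 (1997), 337--360.
\bibitem{BM} P.~Boutaud and P.~Maillard. Seneta--Heyde norming for branching random walks with $\alpha$-stable spine. Preprint, 2020.
\bibitem{Br78} M.~Bramson. Minimal displacement of branching random walk. \emph{Z. Wahrsch. Verw. Gebiete} 45 (1978), 89--108.
\bibitem{Br83} M.~Bramson. Convergence of solutions of the Kolmogorov equation to travelling waves. \emph{Mem. Amer. Math. Soc.} 44 (1983), no.~285.
\bibitem{BDZ} M.~Bramson, J.~Ding and O.~Zeitouni. Convergence in law of the maximum of nonlattice branching random walk. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 52 (2016), 1897--1924.
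\bibitem{BZ} M.~Bramson and O.~Zeitouni. Tightness for a family of recursion equations. \emph{Ann. Probab.} 37 (2009), 615--653.
\bibitem{CE} K.~L.~Chung and P.~Erd\H{o}s. Probability limit theorems assuming only the first moment I. \emph{Mem. Amer. Math. Soc.} 6 (1951).
\bibitem{DH} F.~M.~Dekking and B.~Host. Limit distributions for minimal displacement of branching random walks. \emph{Probab. Theory Related Fields} 90 (1991), 403--426.
\bibitem{Erd} P.~Erd\H{o}s. On a lemma of Littlewood and Offord. \emph{Bull. Amer. Math. Soc.} 51 (1945), 898--902.
\bibitem{Ham} J.~M.~Hammersley. Postulates for subadditive processes. \emph{Ann. Probab.} 2 (1974), 652--680.
\bibitem{Han} T.~S.~Han. Nonnegative entropy measures of multivariate symmetric correlations. \emph{Inform. and Control} 36 (1978), 133--156.
\bibitem{HR} S.~C.~Harris and M.~I.~Roberts. The many-to-few lemma and multiple spines. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 53 (2017), 226--242. arXiv:1106.4761.
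\bibitem{HS} Y.~Hu and Z.~Shi. Minimal position and critical martingale convergence in branching random walks, and directed polymers on disordered trees. \emph{Ann. Probab.} 37 (2009), 742--789.
\bibitem{KV} V.~A.~Kaimanovich and A.~M.~Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11 (1983), 457--490.
\bibitem{Kin} J.~F.~C.~Kingman. The first birth problem for an age-dependent branching process. \emph{Ann. Probab.} 3 (1975), 790--801.
\bibitem{LS} S.~P.~Lalley and T.~Sellke. A conditional limit theorem for the frontier of a branching Brownian motion. \emph{Ann. Probab.} 15 (1987), 1052--1061.
\bibitem{Lyo} R.~Lyons. A simple path to Biggins' martingale convergence for branching random walk. In \emph{Classical and Modern Branching Processes}, Springer, 1997, 217--221.
\bibitem{Mad} T.~Madaule. Convergence in law for the branching random walk seen from its tip. \emph{J. Theoret. Probab.} 30 (2017), 27--63.
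\bibitem{McD} C.~McDiarmid. Minimal positions in a branching random walk. \emph{Ann. Appl. Probab.} 5 (1995), 128--139.
\bibitem{Sto} C.~Stone. A local limit theorem for nonlattice multi-dimensional distribution functions. \emph{Ann. Math. Statist.} 36 (1965), 546--551.
\end{thebibliography}

\end{document}
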